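\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\title{QUANTITATIVE EQUIDISTRIBUTION ALONG SQUARES\\ FOR TRANSLATION FLOWS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on almost every translation surface of genus at least two, every infinite vertical orbit equidistributes at the times $n^2$, with a power saving. The sampled orbit is in fact normal: any fixed number of consecutive samples are asymptotically independent. The same holds at the times $\lfloor\alpha n^2\rfloor$ for every orbit of a typical interval exchange transformation which is not of rotation class, for almost every $\alpha$. The proof combines polynomial weak mixing with a sharp Kakeya-type inequality for parabolas sampled at the integers, which we derive from decoupling for the cone.
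\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{translation surface} is a closed surface obtained from finitely many Euclidean polygons by gluing pairs of sides by translations. Moving upwards at unit speed defines its \emph{vertical flow} $(\phi_t)$, whose first return maps to horizontal segments are interval exchange transformations (IETs). The typical vertical flow is uniquely ergodic (Masur \cite{Mas}, Veech \cite{Ve}), and its ergodic averages converge at a polynomial rate (see \cite{AtF}). It is never mixing \cite{Kat}, but in genus at least two it is weakly mixing \cite{AF}. Polynomial versions of weak mixing are due to Forni \cite{Fo} and to Bufetov and Solomyak \cite{BS}. Avila, Forni and Safaee \cite{AFS} obtained a polynomial rate for typical IETs which are not of rotation class, that is, whose Rauzy class contains no rotation.

A basic test of such quantitative information is whether it controls individual orbits at a sparse set of times. By Bourgain's theorem \cite{Bo}, ergodic averages along the squares converge at almost every point. Convergence at \emph{every} point can fail for uniquely ergodic systems \cite{Pa}. It holds for rotations by Weyl's theorem and for nilsystems by \cite{Le,GT}, where differencing lowers the degree of the polynomial. The corresponding question for horocycle flows goes back to Shah \cite{Sh} and Margulis \cite{Mar}. Venkatesh's method \cite{Ven} turns bounds on twisted ergodic integrals into equidistribution at the times $n^{1+\delta}$ for small $\delta$ (see also \cite{FFT,Au}), but it does not reach the squares.

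The first weakly mixing systems in which all square orbits equidistribute were constructed by Kasprzak \cite{Kas}, under a strong rigidity condition. In a symbolic setting, Mauduit and Rivat \cite{MR} proved that the Thue--Morse sequence equidistributes along the squares, and Drmota, Mauduit and Rivat \cite{DMR} proved that this subsequence is normal. Their arguments depend on the carry structure of digital expansions.

In this paper we settle the question for typical translation flows in every genus $g\ge2$, and we obtain normality as well. For a metric space $Y$ with a probability measure $\mu$, and a sequence $(y_n)$ in $Y$, put
\begin{equation}
D_N^\ell(y_n)=\sup_{\|F\|_L\le1}\left|\frac1N\sum_{n=1}^N F(y_n,\dots,y_{n+\ell-1})-\int_{Y^\ell}F\,d\mu^{\otimes\ell}\right|.
\end{equation}
Here $Y^\ell$ has the maximum metric and $\|F\|_L=\sup|F|+\operatorname{Lip}(F)$. The sequence is \emph{normal} if $D_N^\ell(y_n)\to0$ for every $\ell\ge1$. For us $Y$ is a surface with its flat metric and area, or $[0,1)$ with Lebesgue measure.

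\begin{thm}\label{flows}
Let $\mathcal H$ be a stratum of unit area translation surfaces of genus at least two, and let $\ell\ge1$. There exists $\delta=\delta(\mathcal H,\ell)>0$ such that, for Masur--Veech almost every $M\in\mathcal H$, there is a constant $C$ with
\begin{equation}
D_N^\ell\big(\phi_{n^2+bn}(x)\big)\le CN^{-\delta}
\end{equation}
for all $N\ge1$, all $b\in[0,N]$, and every $x\in M$ whose forward orbit avoids the singularities.
\end{thm}

\begin{thm}\label{iets}
Let $\pi$ be an irreducible permutation on $d$ symbols, not of rotation class. For all length vectors $\lambda$ outside a subset of the simplex of Hausdorff dimension less than $d-1$, the IET $T=T_{\lambda,\pi}$ has the following property. For every $\ell\ge1$ there exists $\delta=\delta(\pi,\ell)>0$ such that, for all $\alpha>0$ outside a set of Hausdorff dimension at most $1-\delta$, there is a constant $C$ with
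\begin{equation}
D_N^\ell\big(T^{\lfloor\alpha n^2\rfloor}(x)\big)\le CN^{-\delta}
\end{equation}
for all $N\ge1$ and every $x\in[0,1)$.
\end{thm}

On a torus the conclusion of Theorem~\ref{flows} is false for $\ell=3$, because the second differences of the samples are constant. In higher genus the samples have the statistics of an independent process, although the flow has zero entropy. This gives a Wiener--Wintner theorem along the squares, with no exceptional orbits.

\begin{cor}\label{ww}
For almost every $M\in\mathcal H$, and every $x$ whose forward orbit avoids the singularities, the sequence $(\phi_{n^2}(x))$ is normal. Moreover
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N w(S^nz)\,f(\phi_{n^2}(x))=0
\]
for every continuous zero-average function $f$, every homeomorphism $S$ of zero topological entropy of a compact metric space $Z$, every $w\in C(Z)$ and every $z\in Z$.
\end{cor}

The difficulty is the uniformity in $x$. Up to time $N^2$ there are about $N^2$ essentially different orbits. If the time step $\alpha$ is random, a variance estimate can at best show that one given orbit is badly distributed with probability about $1/N$. This is far from enough for a union bound.

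We work instead with the \emph{jets}
\[
j_nP=\big(P(n),P'(n),\alpha\big)\in\R^3
\]
of a polynomial $P(n)=\alpha n^2+bn+r$. A jet determines the block of sampling times that follows it, and for $n\le N$ the relevant jets lie in a box of size about $N^2\times N\times1$. Polynomial weak mixing implies that only a polynomially small fraction of this box produces a badly distributed short block. The following inequality shows that, for most $\alpha$, no choice of $b$ and $r$ can put many jets in such a set.

\begin{thm}\label{kakeya}
Let $\alpha_0,\epsilon>0$. Let $E\subset\R^3$ be a union of $K$ unit lattice cubes, let $N\ge1$ and let $0<\rho\le1$. Consider the set of $\alpha\ge\alpha_0$ for which some real quadratic polynomial $P$ with leading coefficient $\alpha$ satisfies
\[
\#\{1\le n\le N: j_nP\in E\}\ge\rho N.
\]
This set has Lebesgue measure at most $C(\alpha_0,\epsilon)\,\rho^{-6}KN^{-3+\epsilon}$.
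\end{thm}

For $\rho=1$ the bound is sharp up to $N^\epsilon$, both for a neighborhood of the jets of one parabola and for the whole box. Because of the factor $N^\epsilon$, our argument needs a polynomial rate of weak mixing.

We deduce Theorem~\ref{kakeya} from the cone decoupling theorem of Bourgain and Demeter \cite{BD}. The link between cone estimates and tangencies of plane curves is due to Wolff \cite{Wo}, and our frequency decomposition near the vertex of the cone is in the spirit of \cite{GWZ,G+}. The additional ingredient is that one parabola with many jets in $E$ produces $N$ others, by integer translation of $n$. The estimate for short blocks is a quantitative form of Furstenberg's argument that weak mixing implies weak mixing of all orders \cite{Fu77}.

If all the coefficients are random, the same translation argument works in every degree and needs no mixing hypothesis.

\begin{thm}\label{higher}
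Let $(\phi_t)$ be a minimal, uniquely ergodic translation flow and let $k\ge2$. For Lebesgue almost every polynomial $P(n)=b_1n+\dots+b_kn^k$ with positive coefficients, $(\phi_{P(n)}(x))$ equidistributes for every $x$ whose forward orbit avoids the singularities. The same holds for $(T^{\lfloor P(n)\rfloor}(x))$, for every $x$, if $T$ is a minimal, uniquely ergodic IET.
\end{thm}

By \cite{KMS}, this applies to every rational billiard in almost every direction.

Our method needs a continuous time scale. For surfaces it is supplied by the Teichm\"uller flow, which is why Theorem~\ref{flows} concerns the squares themselves. We do not prove that one may take $\alpha=1$ in Theorem~\ref{iets}, and we do not treat the times $n^k$ for $k\ge3$.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} sets up a common notation for flows and IETs, records the results that we quote, and shows that all long orbit segments are close to pieces of a few fixed orbits. Section~\ref{sec:kakeya} proves Theorem~\ref{kakeya} and involves no dynamics. In section~\ref{sec:blocks} we estimate the proportion of badly distributed blocks. In section~\ref{sec:main} we combine these estimates into a general criterion (Theorem~\ref{criterion}) and deduce the remaining results above.

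\section{Preliminaries}\label{sec:prelim}

\subsection{Flows and interval exchanges}

A \emph{system} $(Y,\mu,(\phi_t)_{t\in G})$ is one of the following.
\begin{itemize}
\item $G=\R$, and $(\phi_t)$ is a minimal vertical flow on a unit area translation surface $Y$. We put $[t]=t$.
\item $G=\Z$, and $\phi_t=T^t$ for a right-continuous IET $T$ of $Y=[0,1)$. We put $[t]=\lfloor t\rfloor$.
\end{itemize}
A point is \emph{regular} if its orbit is defined for all $t\in G$, and \emph{forward regular} if it is defined for all $t\ge0$. For an IET every point is regular. If $I$ is an interval of $G$, then $|I|$ is its Haar measure and $\E_{t\in I}$ is the average over $I$. Observables are real valued. We write $X\ll X'$ or $X=O(X')$ if $|X|\le CX'$. The constant may depend on the system and on parameters that have been fixed.

Let $\mathcal S$ be the space of smooth functions on the surface which are constant near each singularity or, for an IET, the space of smooth functions on $[0,1]$. The norms $\|\cdot\|_{C^\nu}$ are taken in flat coordinates. A \emph{partition of unity at scale $\epsilon$} consists of $O(\epsilon^{-2})$ nonnegative functions $\chi_i\in\mathcal S$ with sum $1$ and $\|\chi_i\|_{C^\nu}\ll_\nu\epsilon^{-\nu}$, whose supports have diameter at most $\epsilon$ and bounded overlap. Such partitions exist for all small $\epsilon$.

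\subsection{Polynomial weak mixing}

\begin{definition}
Let $\nu\in\mathbb N$ and $0<\gamma\le1$. A system is \emph{$(\nu,\gamma)$-weakly mixing} if, for all zero-average $f\in\mathcal S$, all $g\in L^2(\mu)$, all regular $u$ and all $L\ge1$,
\begin{align}
\big|\E_{0\le t<L}\,f(\phi_tu)\big|&\ll\|f\|_{C^\nu}L^{-\gamma},\label{erg}\\
\E_{0\le t<L}\,|\langle f\circ\phi_t,g\rangle|&\ll\|f\|_{C^\nu}\|g\|_2L^{-\gamma}.\label{wm}
\end{align}
\end{definition}

\begin{thm}[\cite{AtF,Fo,AFS}]\label{input}
\begin{enumerate}
\item For every stratum of genus at least two there exist $\nu,\gamma$ such that the vertical flow of almost every surface is $(\nu,\gamma)$-weakly mixing.
\item If $\pi$ is irreducible and not of rotation class, there exists $\gamma$ such that $T_{\lambda,\pi}$ is $(1,\gamma)$-weakly mixing for all $\lambda$ outside a set of Hausdorff dimension less than $d-1$.
\end{enumerate}
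\end{thm}

For flows, \eqref{erg} is the main theorem of \cite{AtF}, restated as Theorem 1.4 in \cite{Fo}, and \eqref{wm} follows from Corollary 1.11 of \cite{Fo} by the Cauchy--Schwarz inequality. The Sobolev norms used there are dominated on $\mathcal S$ by a $C^\nu$ norm. For IETs, \eqref{wm} follows in the same way from Theorem 1.5 of \cite{AFS}, and \eqref{erg} is proved in section 7.1 of that paper. It extends to the orbits of the discontinuities by right continuity. We use the numbering of the arXiv versions.

\subsection{Orbit segments}

The next lemma is a form of the familiar linear complexity of IETs.

\begin{lemma}\label{cover}
For $R\ge1$ and $0<\epsilon<1$ there is a set $U$ of $O(1/\epsilon)$ regular points with the following property. For every forward regular $x$ there exist $u\in U$ and $r\in G$, with $|r|\ll R$, such that
\[
\operatorname{dist}(\phi_tx,\phi_{t+r}u)\le\epsilon\qquad\text{for all }t\in G\cap[0,R].
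\]
The implied constants depend only on the system.
\end{lemma}

\begin{proof}
Consider first an IET. Choose a set $V$ of $O(1/\epsilon)$ points which contains the left endpoints of the exchanged intervals and cuts $[0,1)$ into half-open intervals of length at most $\epsilon$. The points $T^{-j}v$, for $v\in V$ and $0\le j\le R$, cut $[0,1)$ into finitely many half-open cells. By induction on $j\le R$, the map $T^j$ translates each cell into one of the intervals determined by $V$.

Take $\iota>0$ smaller than the length of every cell and put $U=V+\iota$. If the cell containing $x$ has left endpoint $T^{-j}v$, it also contains $T^{-j}v+\iota=T^{-j}(v+\iota)$. We may therefore take $u=v+\iota$ and $r=-j$.

A minimal translation flow is a special flow over an IET of a horizontal segment, with roof constant on each exchanged interval. Apply the construction to this IET, with $O(R)$ iterates, and choose $\iota$ outside a countable set so that $U$ consists of regular points. Two points at the same height over the same cell remain in a common rectangle up to time $R$, at equal heights and at horizontal distance at most $\epsilon$. The assertion follows.
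\end{proof}

\subsection{Decoupling}

The \emph{spectrum} of a function is the support of its Fourier transform. The first statement below is Theorem 1.2 of \cite{BD} in $\R^3$, after a linear change of variables and a splitting into boundedly many families. The second is the decoupling theorem of \cite{BDG}, which we need only for Theorem~\ref{higher}.

\begin{thm}\label{dec}
Fix $C\ge1$ and $\epsilon>0$. The inequality
\[
\Big\|\sum_{j=1}^Lv_j\Big\|_p\ll L^\epsilon\Big(\sum_{j=1}^L\|v_j\|_p^2\Big)^{1/2}
\]
holds in each of the following cases.
\begin{enumerate}
\item $p=6$, and $v_j\in L^6(\R^3)$ has spectrum in
\[
\big\{\tfrac12\le X_1\le2,\quad |X_2/X_1-j/L|\le C/L,\quad |X_1X_3-X_2^2|\le C/L^2\big\}.
\]
\item $p=k(k+1)$, and $v_j\in L^p(\R^k)$ has spectrum within distance $CL^{-k}$ of the arc $\{(s,\dots,s^k):(j-1)/L\le s\le j/L\}$.
\end{enumerate}
\end{thm}

These inequalities are unaffected by invertible linear changes of variables.

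\section{Exclusion of leading coefficients}\label{sec:kakeya}

Let $\Psi$ be the volume preserving linear map of $\R^3$ whose iterates are
\[
\Psi^n(t,\beta,\alpha)=(t+n\beta+n^2\alpha,\ \beta+2n\alpha,\ \alpha).
\]
Thus $j_nP=\Psi^n(j_0P)$. For functions on $\R^3$ define
\[
A_Ng=\sum_{n=1}^Ng\circ\Psi^n,\qquad
\|v\|_*=\Big(\int_\R\sum_{j\in\Z}\ \sup_{t\in\R,\ \beta\in[j,j+1)}|v(t,\beta,\alpha)|^6\,d\alpha\Big)^{1/6}.
\]

\begin{prop}\label{max}
Let $N$ be a power of two and let $g$ be a Schwartz function with spectrum in $[-1,1]^3$. For every $\epsilon>0$,
\[
\|A_Ng\|_*\ll_\epsilon N^{2/3+\epsilon}\|g\|_6.
\]
\end{prop}

\begin{proof}
Composition with $\Psi^n$ sends the frequency $(\xi,\eta,\zeta)$ to
\begin{equation}\label{freq}
\Xi=(\xi,\ n\xi+\eta,\ n^2\xi+2n\eta+\zeta),\qquad\text{and}\qquad \Xi_1\Xi_3-\Xi_2^2=\xi\zeta-\eta^2.
\end{equation}

\emph{Step 1: decomposition.} Fix a smooth even function $\theta$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Below, $\tau$ and $\sigma$ are powers of two with
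\[
1/N\le\tau\le1,\qquad \tau/N\le\sigma\le2\tau^2.
\]
Put
\begin{align*}
p_\tau(\xi,\eta)&=\theta(\xi/\tau^2)\theta(\eta/\tau)-\theta(4\xi/\tau^2)\theta(2\eta/\tau),\\
q_{\tau,\sigma}(\xi)&=\theta(\xi/\sigma)-\theta(2\xi/\sigma),
\end{align*}
where the subtracted terms are omitted for $\tau=1/N$ and for $\sigma=\tau/N$, respectively. The $O(\log^2(2N))$ functions $p_\tau(\xi,\eta)q_{\tau,\sigma}(\xi)\theta(\zeta)$ add up to $1$ on $[-1,1]^3$. As Fourier multipliers they are uniformly bounded on $L^p$ for $1\le p\le\infty$.

Fix one of these multipliers and call it $\Pi$. It suffices to prove the required bound for $A_N\Pi g$. On the support of the multiplier,
\[
|\xi|\le2\sigma,\qquad|\eta|\le2\tau,\qquad|\zeta|\le2,
\]
and in addition
\begin{align}
|\xi|\ge\tau^2/4\ \text{ or }\ |\eta|\ge\tau/2&\qquad\text{if }\tau>1/N,\label{nondeg}\\
|\xi|\ge\sigma/2&\qquad\text{if }\sigma>\tau/N.\label{annulus}
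\end{align}
Put $m=\max(1,\tau/\sigma)$, so that $\tau/\sigma\le m\le2\tau/\sigma$ and $m\le N$. Divide $\{1,\dots,N\}$ into $N/m$ intervals $J$ of length $m$, and let
\[
v_J=\sum_{n\in J}(\Pi g)\circ\Psi^n.
\]

\emph{Step 2: orthogonality within an interval.} We claim that a given $\Xi$ arises through \eqref{freq} from the support of the multiplier for only $O(1/\tau)$ values of $n\le N$. This is trivial if $\tau=1/N$. Otherwise let
\[
Q(s)=\Xi_3-2s\Xi_2+s^2\Xi_1.
\]
Then \eqref{freq} gives $\zeta=Q(n)$, $\eta=-Q'(n)/2$ and $\xi=\Xi_1$. In particular $|Q(n)|\le2$. If $|\Xi_1|\ge\tau^2/4$, the set $\{|Q|\le2\}$ consists of at most two intervals of length $O(1/\tau)$. If $|\Xi_1|<\tau^2/4$, then $|Q'(n)|\ge\tau$ by \eqref{nondeg}, and the set $\{|Q|\le2,\ |Q'|\ge\tau\}$ consists of at most two intervals of length at most $4/\tau$. This proves the claim.

By Plancherel's theorem and the Cauchy--Schwarz inequality, the operator $g\mapsto v_J$ has norm $O((m/\tau)^{1/2})$ on $L^2(\R^3)$. Its norm on $L^\infty(\R^3)$ is $O(m)$. Interpolation gives
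\begin{equation}\label{group}
\|v_J\|_6\ll m^{5/6}\tau^{-1/6}\|g\|_6.
\end{equation}

\emph{Step 3: decoupling the intervals.} Suppose that $\sigma>\tau/N$. By \eqref{annulus} we may treat the two signs of $\xi$ separately, and by symmetry we take $\xi>0$. In the coordinates
\[
X=\Big(\frac{\Xi_1}{\sigma},\ \frac{\Xi_2}{\sigma N},\ \frac{\Xi_3}{\sigma N^2}\Big),
\]
the spectrum of $(\Pi g)\circ\Psi^n$ satisfies $\frac12\le X_1\le2$ and, by \eqref{freq},
\[
\Big|\frac{X_2}{X_1}-\frac nN\Big|=\frac{|\eta|}{\xi N}\ll\frac mN,\qquad
|X_1X_3-X_2^2|\ll\frac{\sigma+\tau^2}{\sigma^2N^2}\ll\frac{m^2}{N^2}.
\]
Hence the first case of Theorem~\ref{dec} applies to the functions $v_J$, with $L=N/m$. Together with \eqref{group} it gives
\begin{equation}\label{L6}
\|A_N\Pi g\|_6\ll N^\epsilon(N/m)^{1/2}m^{5/6}\tau^{-1/6}\|g\|_6
\ll N^{1/2+\epsilon}\tau^{1/6}\sigma^{-1/3}\|g\|_6.
\end{equation}
If $\sigma=\tau/N$ there is only one interval $J$, and \eqref{L6} follows from \eqref{group} alone.

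\emph{Step 4: the supremum.} Put $B=\max(1,N\sigma)$. The function $v=A_N\Pi g$ has spectrum in $\{|\Xi_1|\le2\sigma,\ |\Xi_2|\le4B\}$. So it is reproduced by convolution in $(t,\beta)$ with $\sigma B\,k_0(\sigma t,B\beta)$, for a fixed Schwartz function $k_0$. By H\"older's inequality, and since $B\ge1$,
\[
\sup_{t\in\R,\ \beta\in[j,j+1)}|v(t,\beta,\alpha)|^6\ll\sigma B\iint\frac{|v(t',\beta',\alpha)|^6}{(1+|\beta'-j|)^2}\,dt'\,d\beta'.
\]
Summing over $j$ and integrating in $\alpha$, we get $\|v\|_*\ll(\sigma B)^{1/6}\|v\|_6$. By \eqref{L6},
\[
\|v\|_*\ll N^{1/2+\epsilon}(B\tau/\sigma)^{1/6}\|g\|_6.
\]
Finally $B\tau/\sigma=\max(\tau/\sigma,N\tau)\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kakeya}]
Fix a nonnegative Schwartz function with spectrum in $[-1,1]^3$ which is at least $1$ on $[0,1]^3$. Let $g$ be the sum of its $K$ translates corresponding to the cubes of $E$. Then $g\ge1_E$, $\|g\|_\infty\ll1$ and $\|g\|_1\ll K$, so $\|g\|_6^6\ll K$. Let $L$ be the power of two with $2N\le L<4N$.

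Let $\mathcal A$ be the set in the statement, let $\alpha\in\mathcal A$, and let $P$ be a corresponding polynomial. For every integer $0\le a<N$, positivity of $g$ gives
\[
A_Lg(j_{-a}P)\ge\sum_{n=1}^Ng(j_nP)\ge\rho N.
\]
The $N$ points $j_{-a}P$ all have third coordinate $\alpha$. Their second coordinates form a progression of step $2\alpha\ge2\alpha_0$, so they meet $\gg N$ of the intervals $[j,j+1)$. Therefore
\[
\operatorname{Leb}(\mathcal A)\cdot N(\rho N)^6\ll\|A_Lg\|_*^6\ll N^{4+\epsilon}K,
\]
by Proposition~\ref{max} with $\epsilon/6$ in place of $\epsilon$.
\end{proof}

\section{Distribution of short blocks}\label{sec:blocks}

In this section we fix a $(\nu,\gamma)$-weakly mixing system and put $\kappa=\gamma/(\nu+1)$.

\subsection{Products of translates}

Products of translates of a Lipschitz function are discontinuous, so we first extend \eqref{erg} and \eqref{wm} to them.

\begin{lemma}\label{products}
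Fix $m\ge1$. Let $S\ge1$ and $g=\prod_{i=1}^mf\circ\phi_{t_i}$, where $|f|\le1$, $\operatorname{Lip}(f)\le S$ and $|t_i|\le S$. For all regular $u$ and all $L\ge1$,
\begin{align}
\big|\E_{0\le t<L}\,g(\phi_tu)-\mu(g)\big|&\ll SL^{-\kappa},\label{erg2}\\
\E_{0\le t<L}\,\big|\mu(g\cdot g\circ\phi_t)-\mu(g)^2\big|&\ll SL^{-\kappa}.\label{wm2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\epsilon=L^{-\kappa}$ is small. Take a partition of unity $(\chi_i)$ at scale $\epsilon$ and put
\[
g^+=\sum_i\Big(\sup_{\operatorname{supp}\chi_i}g\Big)\chi_i,\qquad
g^-=\sum_i\Big(\inf_{\operatorname{supp}\chi_i}g\Big)\chi_i,
\]
with the extrema taken over regular points. Then $g^\pm\in\mathcal S$, $\|g^\pm\|_{C^\nu}\ll\epsilon^{-\nu}$, and $g^-\le g\le g^+$ at regular points.

Let $Z$ be the set of regular points whose orbit comes within $2\epsilon$ of a singularity at some time $|t|\le S$. For an IET, a singularity means an endpoint of an exchanged interval or of its image. Then $\mu(Z)\ll S\epsilon$. If $y\notin Z$ is regular, each $\phi_{t_i}$ acts by translation on the $\epsilon$-ball about $y$, and so $g^+(y)-g^-(y)\le2mS\epsilon$. Thus $\mu(g^+-g^-)\ll S\epsilon$.

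Now apply \eqref{erg} and \eqref{wm} to $g^\pm-\mu(g^\pm)$. Both left-hand sides are $O(S\epsilon+\epsilon^{-\nu}L^{-\gamma})=O(SL^{-\kappa})$.
\end{proof}

\subsection{Multiple correlations}

For the rest of the section, $u$ is a regular point and $I,J\subset G$ are intervals with $|I|,|J|\ge N$. All constants are uniform in $u$, $I$, $J$ and in the shifts $e_i$ below. All exponents depend on the system only through $\nu$ and $\gamma$.

\begin{prop}\label{multi}
There are numbers $\kappa_1\ge\kappa_2\ge\dots>0$ such that the following holds. Let $1\le H\le N^{\kappa_q}$, let $h_1,\dots,h_q$ be distinct integers in $[1,H]$, and let $e_1,\dots,e_q\in G$. If $|f_i|\le1$ and $\operatorname{Lip}(f_i)\le H$, then
\[
\E_{t\in I,\,\beta\in J}\prod_{i=1}^qf_i(\phi_{t+\beta h_i+e_i}u)=\prod_{i=1}^q\mu(f_i)+O_q(N^{-\kappa_q}).
\]
\end{prop}

\begin{proof}
By telescoping, relabeling and dividing one function by $2$, it suffices to treat the case $\mu(f_1)=0$. For measurable functions $F_i\colon G\to[-1,1]$ put
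\[
\Lambda_j(F_1,\dots,F_j)=\E_{t\in I,\,\beta\in J}\prod_{i=1}^jF_i(t+\beta h_i).
\]
We must bound $\Lambda=\Lambda_q(F_1,\dots,F_q)$ for $F_i(t)=f_i(\phi_{t+e_i}u)$.

Let $S$ be a positive integer and $s\in G\cap[0,S)$. The substitution $(t,\beta)\mapsto(t-sh_j,\beta+s)$ fixes $t+\beta h_j$ and changes the average by $O(HS/N)$. Averaging over $s$ and using the Cauchy--Schwarz inequality to remove $F_j$, we obtain
\begin{equation}\label{vdc}
|\Lambda_j(F_1,\dots,F_j)|^2\le\E_{0\le s,s'<S}\,|\Lambda_{j-1}(F_1',\dots,F_{j-1}')|+O(HS/N),
\end{equation}
where $F_i'(t)=F_i(t+(h_i-h_j)s)\,F_i(t+(h_i-h_j)s')$.

Choose an integer $D\ge4/\kappa$ and put
\[
a=\frac{\kappa}{3D^{q-1}},\qquad Q=\lceil N^a\rceil,\qquad S_j=Q^{D^{j-1}},\qquad\kappa_q=2^{1-q}a.
\]
Then $H\le Q=S_1$ and $S_q\ll N^{\kappa/3}$. With $c_j=h_1-h_j$, define
\[
g_1=f_1,\qquad g_j=(g_{j-1}\circ\phi_{c_js_j})\,(g_{j-1}\circ\phi_{c_js_j'})\quad(2\le j\le q).
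\]
Let $m_j$ be the average of $|\mu(g_j)|$ over all $s_i,s_i'\in G\cap[0,S_i)$, $2\le i\le j$. The function $g_j$ is a product of $2^{j-1}$ translates of $f_1$, by times of size at most $qHS_j$.

Apply \eqref{vdc} for $j=q,\dots,2$, with $S=S_j$. The differencing operations commute, so the function that remains is $t\mapsto g_q(\phi_{t+e_1}u)$. Estimating its average in $t$ by \eqref{erg2}, we find
\[
|\Lambda|^{2^{q-1}}\ll m_q+HS_qN^{-\kappa}\ll m_q+Q^{-1}.
\]

It remains to bound $m_q$. Since $c_j$ is an integer with $1\le|c_j|\le H$, every even function $\psi\ge0$ on $G$ satisfies
\[
\E_{0\le s,s'<S_j}\,\psi(c_j(s-s'))\ll H\,\E_{0\le t<HS_j}\,\psi(t).
\]
Take $\psi(t)=|\mu(g_{j-1}\cdot g_{j-1}\circ\phi_t)-\mu(g_{j-1})^2|$. By \eqref{wm2} and $|\mu(g_{j-1})|\le1$,
\[
m_j\le m_{j-1}+O(H^2S_{j-1}S_j^{-\kappa})\le m_{j-1}+O(Q^{-1}),
\]
because $H\le S_{j-1}$ and $S_j^\kappa\ge S_{j-1}^4$. As $m_1=0$, we get $m_q\ll Q^{-1}$, and hence $|\Lambda|\ll N^{-\kappa_q}$.
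\end{proof}

\subsection{Large deviations}

\begin{prop}\label{blocks}
Fix $\ell,B\ge1$ and put $\omega=1/(8\ell+4)$. There exist $\kappa'\in(0,1/2)$ and $C_1$ such that, for every integer $1\le H\le N^{\kappa'}$ and all $e_1,\dots,e_{H+\ell-1}\in G$, the proportion of $(t,\beta)\in I\times J$ with
\[
D_H^\ell\big((\phi_{t+\beta h+e_h}u)_h\big)>C_1H^{-\omega}
\]
is $O(H^{-B})$.
\end{prop}

\begin{proof}
Fix an even integer $p\ge4B+1$ and put $\kappa'=\kappa_{p\ell}/p$. We may assume that $H$ is large. Write $y_h=\phi_{t+\beta h+e_h}u$. Take a partition of unity $(\chi_i)$ at scale $H^{-\omega}$. For each of the $O(H^{2\ell\omega})$ products $\chi=\chi_{i_1}\otimes\dots\otimes\chi_{i_\ell}$, put
\[
Z_\chi=\frac1H\sum_{h=1}^H\Big(\chi(y_h,\dots,y_{h+\ell-1})-\mu^{\otimes\ell}(\chi)\Big).
\]
A function with $\|F\|_L\le1$ is uniformly within $H^{-\omega}$ of a linear combination of these products with coefficients in $[-1,1]$. So if $|Z_\chi|\le H^{-1/4}$ for all $\chi$, then
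\[
D_H^\ell(y_h)\ll H^{-\omega}+H^{2\ell\omega-1/4}=2H^{-\omega}.
\]
This determines $C_1$.

Expand $Z_\chi^p$. The result is a linear combination of products $\prod_hf_h(y_h)$, with coefficients of total absolute value at most $2^p$. Each product involves at most $p\ell$ distinct indices $h$, with $|f_h|\le1$ and $\operatorname{Lip}(f_h)\ll H^\omega$. Apply Proposition~\ref{multi} with $H+\ell$ in place of $H$. It shows that $\E_{t,\beta}Z_\chi^p$ is within $O(N^{-\kappa_{p\ell}})$ of the value it would have if the $y_h$ were independent with law $\mu$.

In the independent case, the term of the $p$-th power indexed by $(h_1,\dots,h_p)$ has mean zero unless each $h_i$ is within $\ell$ of another. There are $O(H^{p/2})$ such tuples. Hence
\[
\E_{t,\beta}Z_\chi^p\ll H^{-p/2}+N^{-\kappa_{p\ell}}\ll H^{-p/2}.
\]
By Markov's inequality, the proportion of $(t,\beta)$ for which some $|Z_\chi|$ exceeds $H^{-1/4}$ is $O(H^{2\ell\omega-p/4})=O(H^{-B})$.
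\end{proof}

\section{Derivation of the main results}\label{sec:main}

\subsection{A criterion for normality along squares}

\begin{thm}\label{criterion}
Consider a $(\nu,\gamma)$-weakly mixing system and let $\ell\ge1$. There exist $\delta=\delta(\nu,\gamma,\ell)>0$ and a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension at most $1-\delta$ such that, for every positive $\alpha\notin\mathcal E$,
\[
D_N^\ell\big(\phi_{[\alpha(n^2+bn)]}x\big)\ll_\alpha N^{-\delta},
\]
uniformly in $N\ge1$, in $b\in[0,N]$ and in the forward regular point $x$.
\end{thm}

\begin{proof}
It suffices to consider $\alpha\in[1/A,A]$ for a fixed integer $A$, provided that $\delta$ does not depend on $A$. Take $\omega,\kappa',C_1$ from Proposition~\ref{blocks} with $B=22$. Let $N$ be a large power of two and put $H=\lfloor N^{\kappa'}\rfloor$.

\emph{Step 1: reduction to few orbits.} Take $U$ from Lemma~\ref{cover} with $R=12AN^2$ and $\epsilon=1/H$, so that $\#U\ll H$. Given $x$, choose $u$ and $r$ as in that lemma. For $b\in[0,N]$ put $P(n)=\alpha(n^2+bn)+r$. Since $r\in G$,
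\begin{equation}\label{shadow}
\operatorname{dist}\big(\phi_{[\alpha(n^2+bn)]}x,\ \phi_{[P(n)]}u\big)\le1/H\qquad(1\le n\le3N).
\end{equation}
For a suitable integer $C_0$, independent of $N$, the jets $j_nP$ with $1\le n\le N$ lie in
\[
\mathcal B=[-C_0N^2,C_0N^2)\times[-C_0N,C_0N)\times[1/A,A].
\]
Let $I$ and $J$ be the intersections of the first two factors with $G$. Call $(t,\beta,\alpha)\in\mathcal B$ \emph{bad} if, for some $u\in U$,
\[
D_H^\ell\big((\phi_{[t+\beta h+\alpha h^2]}u)_h\big)>(C_1+1)H^{-\omega}.
\]

\emph{Step 2: the bad points lie in few cubes.} Consider the sequences
\[
\big([t'+\beta'h+\alpha h^2]\big)_{1\le h<H+\ell},\qquad|t'|,|\beta'|\le1,\quad0\le\alpha\le A.
\]
There is a set $\mathcal P\subset G^{H+\ell-1}$ with $\#\mathcal P\ll H^9$ such that each of them is within $1/H$, in every coordinate, of an element of $\mathcal P$. If $G=\R$, take a net in $(t',\beta',\alpha)$ whose mesh is a small multiple of $H^{-3}$. If $G=\Z$, the sequence is constant on each face of the arrangement of the $O(H^3)$ relevant planes $t'+\beta'h+\alpha h^2=j$, $j\in\Z$, and this arrangement has $O(H^9)$ faces.

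Suppose that $(t,\beta,\alpha)$ is bad. Let $(t_0,\beta_0)$ be any point of $G^2$ in the half-open unit lattice square containing $(t,\beta)$. Taking $t'=t-t_0$ and $\beta'=\beta-\beta_0$, we find $e\in\mathcal P$ with
\[
\big|[t+\beta h+\alpha h^2]-(t_0+\beta_0h+e_h)\big|\le1/H\qquad(1\le h<H+\ell).
\]
For an IET these two integers are equal, and a flow has unit speed. In both cases $(t_0,\beta_0)$ belongs to the exceptional set of Proposition~\ref{blocks} for some pair $(u,e)\in U\times\mathcal P$.

Each unit square meets $G^2$ in a set of Haar measure one. So the number of unit squares which contain the projection of a bad point is
\[
\ll\#U\cdot\#\mathcal P\cdot|I||J|\,H^{-22}\ll N^3H^{-12}.
\]
Let $E$ be the union of all unit lattice cubes within distance $3$ of a bad point. It consists of $O(N^3H^{-12})$ cubes.

\emph{Step 3: the exceptional set.} Let $\mathcal E_N$ be the set of $\alpha\in[1/A,A]$ such that some quadratic polynomial with leading coefficient $\alpha$ has a bad jet at $N/H$ or more of the integers $1\le n\le N$. Changing the leading coefficient by at most $N^{-2}$ moves these jets by at most $3$. Hence Theorem~\ref{kakeya}, with $\rho=1/H$, $\alpha_0=1/(2A)$ and $\epsilon=\kappa'$, shows that the $N^{-2}$-neighborhood of $\mathcal E_N$ has measure
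\[
\ll N^{\kappa'}H^6H^{-12}\ll N^{-5\kappa'}.
\]
Thus $\mathcal E_N$ is covered by $O(N^{2-5\kappa'})$ intervals of length $N^{-2}$. It follows that the set $\mathcal E=\limsup_j\mathcal E_{2^j}$ has Hausdorff dimension at most $1-5\kappa'/2$.

\emph{Step 4: conclusion.} Let $\alpha\notin\mathcal E$ and let $N'$ be a large integer. Let $N$ be the power of two with $N/2<N'\le N$, so that $\alpha\notin\mathcal E_N$. Given $x$ and $b\in[0,N']$, take $u$ and $P$ as in Step 1. For $\|F\|_L\le1$ put
\[
a_n=F\big(\phi_{[P(n)]}u,\dots,\phi_{[P(n+\ell-1)]}u\big)-\mu^{\otimes\ell}(F).
\]
Then
\[
\frac1{N'}\sum_{n=1}^{N'}a_n=\frac1{N'}\sum_{n=1}^{N'}\Big(\frac1H\sum_{h=1}^Ha_{n+h}\Big)+O(H/N).
\]
Since $P(n+h)=P(n)+P'(n)h+\alpha h^2$, the inner average is $O(H^{-\omega})$ unless $j_nP$ is bad. Fewer than $N/H$ values of $n$ give a bad jet. Together with \eqref{shadow}, this yields
\[
D_{N'}^\ell\big(\phi_{[\alpha(n^2+bn)]}x\big)\ll H^{-\omega}+H^{-1}+H/N\ll(N')^{-\kappa'\omega}.
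\]
We take $\delta=\kappa'\omega$, which is less than $5\kappa'/2$. Small values of $N'$ are absorbed in the constant.
\end{proof}

\subsection{Typical flows and interval exchanges}

Theorem~\ref{iets} follows at once from Theorems~\ref{input} and~\ref{criterion}.

\begin{proof}[Proof of Theorem~\ref{flows}]
Take $\nu,\gamma$ from Theorem~\ref{input} and $\delta$ from Theorem~\ref{criterion}. Let $\mathcal G\subset\mathcal H$ be the set of surfaces which satisfy the conclusion with this $\delta$. It is a Borel set, because for each $N$ the supremum of the discrepancy over $x$ and $b$ is a lower semicontinuous function of the surface.

Let $g_s=\operatorname{diag}(e^s,e^{-s})$. The affine map $M\to g_sM$ is bi-Lipschitz and preserves area. It conjugates the time $e^st$ map of the vertical flow of $M$ to the time $t$ map of the vertical flow of $g_sM$. By Theorem~\ref{criterion} with $\alpha=e^s$, for almost every $M$ we have $g_sM\in\mathcal G$ for almost every $s$. By Fubini's theorem there is an $s$ such that $g_sM\in\mathcal G$ for almost every $M$. Since $g_s$ preserves the Masur--Veech measure, $\mathcal G$ has full measure.
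\end{proof}

\begin{proof}[Proof of Corollary~\ref{ww}]
Intersecting the full measure sets of Theorem~\ref{flows} over all $\ell$ gives normality. In other words, $(\phi_{n^2}x)_{n\ge1}$ is a generic point of the Bernoulli measure $\mu^{\otimes\mathbb N}$ for the shift on $M^{\mathbb N}$. Consider the orbit of this point and $z$ under the product of the shift and $S$. Every limit of its empirical measures is a joining of a Bernoulli system with a system of zero entropy. Such systems are disjoint \cite{Fu67}, so the limit is a product measure, and the averages tend to zero.
\end{proof}

\subsection{Polynomials of higher degree}

Fix $k\ge2$, and put $p=k(k+1)$ and $\Gamma(s)=(1,s,\dots,s^k)$. We need a conical version of the second case of Theorem~\ref{dec}. It follows by the standard iteration of \cite{PS,BD}, which we recall.

\begin{lemma}\label{conic}
Suppose that $v_n\in L^p(\R^{k+1})$ has spectrum within $O(N^{-k})$ of the segment $\{\xi\Gamma(n/N):1\le\xi\le2\}$, for $1\le n\le N$. Then
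\[
\Big\|\sum_nv_n\Big\|_p\ll_\epsilon N^\epsilon\Big(\sum_n\|v_n\|_p^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $L=\lceil N^\epsilon\rceil$ with $\epsilon<1$. By a smooth partition of the first frequency coordinate, at the cost of a factor $O(L^k)$, we may assume that this coordinate is $\xi_0+O(L^{-k})$ on all the spectra.

Consider an interval of indices $n_0<n\le n_0+m$ with $m\ge L$. The linear map which sends $\Gamma((n_0+ms)/N)$ to $\Gamma(s)$ for all $s$ has norm $O((N/m)^k)$. It carries the spectrum of $v_n$ into the $O(L^{-k})$-neighborhood of $\xi_0\Gamma((n-n_0)/m)$. Apply Theorem~\ref{dec} in the last $k$ variables and integrate in the first. This decouples the interval into $L$ subintervals, at the cost of a factor $O_\epsilon(L^\epsilon)$.

After $O(1/\epsilon)$ steps the intervals have length $O(L)$, and we finish by the triangle inequality. The total loss is $O_\epsilon(N^{O(\epsilon)})$, and $\epsilon$ is arbitrary.
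\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
Fix a zero-average function $f$ with $\|f\|_L\le1$, a small $\rho>0$ and an integer $A$. For $b\in[1/A,A]^k$ write $P_b(n)=b_1n+\dots+b_kn^k$. Let $\psi$ be the inverse Fourier transform of the cutoff $\theta$ of section~\ref{sec:kakeya}, and let $\psi_s(t)=s^{-1}\psi(t/s)$. For regular $u$ put
\[
f_u(t)=f(\phi_{[t]}u),\qquad F_u=f_u*(\psi_{1/W}-\psi_W).
\]
The ergodic averages of $f$ tend to zero uniformly over regular points, so $f_u*\psi_W\to0$ uniformly in $u$ and $t$ as $W\to\infty$. We can therefore fix $W$ such that $|F_u-f_u|\le\rho$ for all $u$. For a flow this holds on all of $\R$, and for an IET it holds at distance at least $\rho$ from $\Z$. The functions $F_u$ are bounded by an absolute constant, are uniformly Lipschitz, and have spectrum in $\{1/W\le|\xi|\le2W\}$.

Identify a polynomial $P$ of degree at most $k$ with its coefficients $(c_0,\dots,c_k)$. For a large constant $C_0$, let $\mathcal B$ be the box $|c_j|\le C_0N^{k-j}$, of volume comparable to $N^{p/2}$. In the coordinates $z_j=c_jN^j$ it is a cube of side $2C_0N^k$, and $P(n)=z\cdot\Gamma(n/N)$. Take a Schwartz function $w$ with spectrum in the unit ball and $|w|\ge1$ on $[-C_0,C_0]^{k+1}$. Split $F_u$ smoothly into boundedly many pieces with spectra of the form $\pm[\xi_0,2\xi_0]$, and apply Lemma~\ref{conic} to the corresponding pieces of $w(N^{-k}z)F_u(z\cdot\Gamma(n/N))$. We obtain
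\[
\int_{\mathcal B}\Big|\sum_{n=1}^NF_u(P(n))\Big|^p\,dP\ll N^{p/2+1/2}\operatorname{vol}(\mathcal B)\ll N^{p+1/2}.
\]
Put $m_u(P)=|N^{-1}\sum_{n\le N}F_u(P(n))|$. Then $\Omega_u=\{P\in\mathcal B:m_u(P)\ge\rho\}$ has volume $O(N^{1/2})$.

Take $U$ from Lemma~\ref{cover} with $R=kAN^k$ and $\epsilon=\rho$, so that $\#U\ll1$. For $u\in U$, let $\mathcal E_{N,u}$ be the set of $b\in[1/A,A]^k$ such that $m_u(r+P_b)\ge3\rho$ for some $r$ in the range given by that lemma. Since $F_u$ is Lipschitz, $m_u(r'+P_b)\ge2\rho$ for all $r'$ in an interval of fixed length about $r$. These polynomials $r'+P_b$ form a set of volume $\gg\operatorname{Leb}(\mathcal E_{N,u})$.

If $c>0$ is small, the volume preserving maps $P\mapsto P(\cdot+a)$, for integers $0\le a\le cN$, carry this set into $\Omega_u$. Their images have bounded overlap. Indeed, the leading coefficient $b_k\ge1/A$ is unchanged and the next one becomes $b_{k-1}+kab_k$, where $b_{k-1}\in[1/A,A]$ because $k\ge2$. Therefore
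\[
\operatorname{Leb}(\mathcal E_{N,u})\ll N^{-1}\operatorname{vol}(\Omega_u)\ll N^{-1/2}.
\]

By the Borel--Cantelli lemma, almost every $b$ avoids $\bigcup_{u\in U}\mathcal E_{N,u}$ for all large $N$ of the form $\lfloor(1+\rho)^j\rfloor$. In the case of an IET we may also assume, by Weyl's theorem, that the proportion of $n$ with $P_b(n)$ within $\rho$ of $\Z$ tends to $2\rho$. The shift $r$ is then an integer and does not affect this proportion. For such $b$, Lemma~\ref{cover} gives
\[
\limsup_{N\to\infty}\Big|\frac1N\sum_{n=1}^Nf(\phi_{[P_b(n)]}x)\Big|\le C\rho
\]
for every forward regular $x$, with an absolute constant $C$. To conclude, let $\rho\to0$ and $A\to\infty$ along sequences, and let $f$ run through a countable family whose span is dense among the continuous zero-average functions.
\end{proof}

\end{document}
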